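\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{known}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\heis}{\mathfrak{heis}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\tEin}{\widetilde{\mathbf{Ein}}}
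\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\SL}{SL}

\title{The conformal groups of closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to local isomorphism and a compact factor, the identity component $G$ of the conformal group of a closed smooth Lorentzian manifold of dimension at least $3$. This is the conformal counterpart of the theorem of Adams, Stuck and Zeghib on isometry groups. It follows from a rigidity theorem. If $G$ is essential and is not locally isomorphic to a compact group, then the manifold is conformally flat, as the Lorentzian Lichnerowicz conjecture predicts. If $G$ is not locally the product of $\SL_2(\R)$ with a compact group either, then the fundamental group is virtually infinite cyclic.
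\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which connected Lie groups are the identity component of the conformal group of a closed Lorentzian manifold? For isometry groups, the answer has been known since the 1990's. The conformal problem is put forward in \cite{Pec18}, and it is the first of the two motivations of \cite{Pec23}. We solve it here, in all dimensions $n\geq 3$ and for smooth metrics.

\subsection{General context}

Let $(M^n,g)$, $n \geq 3$, be a closed connected smooth Lorentzian manifold. Let $G$ be the identity component of $\Conf(M,[g])$ and $\g$ its Lie algebra. A group of conformal transformations is \emph{essential} if it preserves no metric of the class $[g]$. A Lie algebra is \emph{of compact type} if it is the Lie algebra of a compact group, that is, the sum of a compact semi-simple algebra and an abelian one.

An inessential $G$ is the identity component of an isometry group, so the following applies.

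\begin{known}[\cite{AS,Zeg98a,Zeg98b}]\label{thm:ASZ}
The isometry algebra of a closed Lorentzian manifold is $\s\oplus\cc$, where $\cc$ is of compact type and $\s$ is $0$, $\sl_2(\R)$, a Heisenberg algebra $\heis(2k+1)$, or an oscillator algebra (one of certain extensions $\R\ltimes\heis(2k+1)$ in which $\R$ acts by rotations). All these algebras occur.
\end{known}

When $G$ is essential, the Lorentzian Lichnerowicz conjecture predicts that $M$ is conformally flat. For real-analytic metrics, this is known in dimension $3$ \cite{FM23} and for finite fundamental groups \cite{MP}, and a local version is proved in \cite{DFMPZ}. See \cite{Meh,LMZ} for the locally homogeneous setting. For smooth metrics, Pecastaing proved it when the Levi factor of $G$ is non-compact \cite{Pec18}. In \cite{Pec23}, he showed that an essential connected solvable group embeds locally into $O(2,n)$, and obtained a conformally flat open subset under algebraic assumptions. He asked which subgroups are actually realized, and whether there is a statement comparable to Theorem \ref{thm:ASZ}.

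Conformal flatness alone would not answer this question. It identifies $\g$ with the centralizer of the holonomy group, and the holonomy groups of closed conformally flat manifolds are not classified.

\subsection{Classification of the conformal group}

\begin{theorem}\label{thm:class}
Let $(M^n,g)$, $n\geq 3$, be a closed connected smooth Lorentzian manifold. Its Lie algebra of conformal vector fields is a direct sum $\s\oplus\cc$, where $\cc$ is of compact type and $\s$ is in the following list:
\begin{enumerate}
\item $0$, $\sl_2(\R)$, a Heisenberg algebra or an oscillator algebra, as in Theorem \ref{thm:ASZ};
\item $\so(1,k)$ with $k\geq3$; $\su(1,k)$ or $\so(2,k)$ with $k\geq 2$;
\item $\so(k)\ltimes\R^k$ with $k\geq 2$; $\so(1,k)\ltimes\R^{1,k}$ with $k\geq 1$;
\item for $k \geq 1$, one of
\begin{gather*}
(\sl_2(\R)\oplus\so(k))\ltimes\heis(2k+1),\qquad \uu(k)\ltimes\heis(2k+1),\\
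(\so(2)\oplus\so(k))\ltimes\heis(2k+3).
\end{gather*}
\end{enumerate}
Conversely, every $\s$ in this list occurs for some closed Lorentzian manifold.
\end{theorem}

In (4), the reductive factor acts on the Heisenberg algebra modulo its center as on $\R^2\otimes\R^k$, $\C^k$ and $(\R^2\otimes\R^k)\oplus S^2_0\R^2$ respectively. We do not list the factors $\cc$ that can accompany a given $\s$.

\begin{corollary}
The identity component of the conformal group of a closed Lorentzian manifold of dimension at least $3$ is unimodular.
\end{corollary}

Thus most subgroups of $O(2,n)$ can act only as part of a larger group. This is the case for the affine group of the line, for similarity groups, and for $SO(1,k)\times SO(1,l)$ with $k\geq 3$, $l\geq 2$.

\subsection{Rigidity of essential actions}

\begin{theorem}\label{thm:rigid}
Let $M$ be as in Theorem \ref{thm:class}, and assume that $G$ is essential.
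\begin{enumerate}
\item If $\g$ is not of compact type, then $M$ is conformally flat.
\item If, in addition, $\g$ is not the direct sum of $\sl_2(\R)$ and an algebra of compact type, then $\pi_1(M)$ is virtually infinite cyclic.
\end{enumerate}
\end{theorem}

The exception in (2) is necessary: the infinitely many topological types constructed by Frances \cite{Fra05} carry essential actions of $\sl_2(\R)$ and have large fundamental groups. Global conclusions were known for some large groups, namely semi-simple groups of rank two and $SU(1,k)$ (see \cite{FZ,Pec18}), and nilpotent groups of maximal degree \cite{FM10}.

By (1), the Lichnerowicz conjecture for $G$ reduces to the case where $\g$ is of compact type, for instance $G=\R$. We do not settle that case. It does not affect Theorem \ref{thm:class}.

\subsection{Organization of the article}

Section \ref{s:prelim} collects the tools. Section \ref{s:contract} gives a criterion for local flatness, and two criteria for $M$ to be covered by the Einstein universe. Section \ref{s:flat} proves Theorem \ref{thm:rigid}(1) in three cases: exponential growth, non-abelian nilradical, and actions of the motion group of the Euclidean plane. In the last case neither hyperbolicity nor a non-linear singularity is available. We show instead that non-zero curvature would blow up along a curve spiralling towards a closed light-like hypersurface. Section \ref{s:global} proves Theorem \ref{thm:rigid}(2). Its main point is that the holonomy of such a hypersurface coarsely preserves a causal curve of a Minkowski space. Section \ref{s:proof} deduces Theorem \ref{thm:class}.

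\subsection{Notations and conventions}

We set $m=n-2$. The space $\Ein\simeq \mathbf S^1\times\mathbf S^{n-1}$ is the set of null rays of $\R^{2,n}$, and $\tEin=\R\times\mathbf S^{n-1}$ is its universal cover. We call $M$ \emph{complete} if its universal cover is conformal to $\tEin$; then $\pi_1(M)$ has two ends, so it is virtually infinite cyclic. We write $a\wedge b$ for the map $p\mapsto\la a,p\ra b-\la b,p\ra a$, and $\z(\cdot)$ for centralizers in $\so(2,n)$.

The tensor $W$ is the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$. Norms refer to fixed auxiliary Euclidean metrics on bundles over $M$. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to uniform positive factors.

\section{Tractors and other anterior results}\label{s:prelim}

\subsection{The tractor bundle}

We use the normal Cartan connection in its linear form \cite{BEG,CS}. The class $[g]$ defines a vector bundle $\T\to M$ with a metric of signature $(2,n)$ and a metric connection $\nabla$. Each metric $g$ of the class gives a splitting $\T=\R o^*\oplus TM\oplus\R o$, where $o,o^*$ are null, orthogonal to $TM$, and $\la o,o^*\ra=1$. The ray of $o$ is canonical. With $P$ the Schouten tensor, and $\xi,\eta$ vector fields,
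\[
\nabla_\xi o=\xi,\qquad \nabla_\xi\eta=\nabla^g_\xi\eta-g(\xi,\eta)o^*-P(\xi,\eta)o .
\]
The curvature $\kappa(\xi,\eta)$ kills $o$. Its components are the Weyl and Cotton tensors evaluated on $(\xi,\eta)$. Parallel transport is denoted by $\Par$.

A conformal map $f$, with $f^*g=e^{2\sigma}g$, lifts to a connection-preserving isometry $\T f$ of $\T$. It sends $o$ to $e^{-\sigma}o$ and induces $e^{-\sigma}df$ on $o^\perp/o=TM$.

A conformal field $Y$, with flow $\phi^t_Y$, defines a section $A_Y=\nabla_Y-\mathcal L_Y$ of $\so(\T)$. The map $Y\mapsto A_Y$ is linear and $G$-equivariant, and $A_Y$ vanishes nowhere if $Y\neq0$. The tractor $A_Yo\in o^\perp$ projects to $Y$, and $\T_x\phi_Y^t=\Par\circ\, e^{tA_Y(x)}$, with transport along the orbit. With signs that play no role,
\begin{equation}\label{eq:A}
\nabla_\xi A_Y=\pm\kappa(Y,\xi),\qquad A_{[X,Y]}=-[A_X,A_Y]\pm\kappa(X,Y).
\end{equation}
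If $Y$ is a Killing field of $g$, then for $\eta\in TM$,
\begin{equation}\label{eq:killing}
A_Y\eta=\nabla^g_\eta Y-g(Y,\eta)o^*-P(Y,\eta)o .
\end{equation}
If $M$ is conformally flat, it has a developing map $\widetilde M\to\tEin$ and a holonomy group $\Gamma<O(2,n)$, and $\g\simeq\z(\Gamma)$.

A \emph{null frame} is a basis $(U,e_1,\dots,e_m,V)$ of a tangent space with $U,V$ null, $g(U,V)=1$, and the $e_i$ orthonormal and orthogonal to $U,V$. The \emph{weight} of a component of a covariant tensor is the number of $U$'s minus the number of $V$'s among its arguments. By the Cartan decomposition, $d_xf$ sends some null frame to $(b\beta U',be_i',b\beta^{-1}V')$, where $b=e^\sigma$, $\beta\geq1$, and both null frames are uniformly bounded. The components of $W$ have weights $|j|\leq2$, and in these two frames
\begin{equation}\label{eq:weights}
W_j=b^{d}\beta^{j}\,W'_j,\qquad d=2\text{ if }n\geq4,\quad d=3\text{ if }n=3 .
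\end{equation}

\subsection{Developments of curves}

The \emph{development} of a curve $\gamma$ starting at $x$ is the curve of null rays of $\T_x$ obtained by transporting $o$ back along $\gamma$. A curve is recovered from its development by solving an ordinary differential equation. Since $M$ is compact, every curve from $o$ shorter than a uniform constant is the development of a curve of comparable length. A null geodesic $\Delta$ carries a parallel null plane $\Pi=\Span(o,\dot\Delta)$ and develops into the circle of rays of $\Pi$. We call $\Delta$ \emph{complete} if it develops onto the universal cover of this circle.

The next lemma is the principle behind the holonomy sequences of \cite{Fra12,FM10,FM13}.

\begin{lemma}\label{lem:transport}
Let $f_k\in\Conf(M,[g])$ with $f_k(x)\to y$, and let $c$ be a piecewise smooth curve of null rays of $\T_x$ starting at $o$. Suppose that $(\T_xf_k)c$ converges, piecewise in $C^1$ and up to parametrization, to the development of a curve $\delta$ from $y$; or that its length tends to $0$, in which case $\delta$ is the constant curve. Then $c$ is the development of a curve $\gamma$. The curves $f_k\gamma$ converge to $\delta$ together with their parallel transports, and
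\[
\T_{\gamma(1)}f_k=\Par_{f_k\gamma}\circ\,\T_xf_k\circ\Par_\gamma^{-1}.
\]
\end{lemma}

\begin{proof}
By continuous dependence for differential equations, $(\T_xf_k)c$ is for large $k$ the development of a curve $\delta_k\to\delta$. Take $\gamma=f_k^{-1}\delta_k$.
\end{proof}

\subsection{Nilpotent elements of $\so(2,n)$}\label{ss:nilp}

Non-zero nilpotent elements $E$ fall into five types, named after their non-trivial Jordan blocks \cite{CM}. In the table, the $I$'s are null, the $J$'s are unit vectors, and all are mutually orthogonal.
\[
\begin{array}{l|l|l}
\text{type}&E&\z(E)\\ \hline
{[2,2]}&I_1\wedge I_2&(\sl_2(\R)\oplus\so(m))\ltimes\heis(2m+1)\\
{[3]_+}&I\wedge J,\ J\text{ space-like}&\R\oplus(\so(1,m)\ltimes\R^{1,m})\\
{[3]_-}&I\wedge J,\ J\text{ time-like}&\R\oplus(\so(m+1)\ltimes\R^{m+1})\\
{[3,3]}&I_1\wedge J_1+I_2\wedge J_2&\R\oplus((\so(2)\oplus\so(m-2))\ltimes\heis(2m-1))\\
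{[5]}&\text{principal in }\so(2,3)&\R^2\oplus(\so(m-1)\ltimes\R^{m-1})
\end{array}
\]
The last column is read off from the highest weight vectors in $\Lambda^2\R^{2,n}$ of an $\sl_2$-triple $(H,E,E^-)$. The centralizer of $E$ in $O(2,n)$ is $Z_0\ltimes Z_+$, where $Z_0$ centralizes the triple and $Z_+$ is unipotent. The Lie algebra of $Z_+$ is $\z_+=\ker\ad E\cap\im\ad E$, and $\ad H$ has positive eigenvalues on it. We use the following facts.
\begin{itemize}
\item In types $[3]_-$, $[3,3]$ and $[5]$, the group $Z_0$ is compact.
\item In types $[3]_\pm$, we have $\z_+=I\wedge I^\perp$.
\item In type $[5]$, a hyperplane of $\z_+$ consists of elements of cube zero.
\item In type $[2,2]$, with $\Pi=\im E$, we have $Z_0=\SL(\Pi)\times O(m)$ and $\z_+=(\Pi\wedge\R^m)\oplus\R E$.
\end{itemize}

Let $y$ be a zero of $Y\in\g\setminus\{0\}$ at which $E=A_Y(y)$ is nilpotent, so that $Eo=0$. If $E=I\wedge J$ has type $[3]_+$, we call $y$ a \emph{vertex} when $o\in\R I$, and a \emph{linear} zero otherwise. By inspection, at a nilpotent zero which is not linear, $o$ lies in the image of the last non-zero power of $E$.

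\subsection{Two results on essential groups}

\begin{known}[Pecastaing]\label{thm:P}
\ 
\begin{enumerate}
\item \textup{\cite[\S2]{Pec18}} If $G$ contains an inessential subgroup locally isomorphic to $\SL_2(\R)$, then $G$ is inessential.
\item \textup{\cite[Cor.~1.2 and \S4.3]{Pec23}} If $G$ is essential, with compact Levi factor and non-abelian nilradical, then $\g$ contains a Heisenberg algebra $\Span(X,Y,Z)$, $[X,Y]=Z$, such that $Z$ has a zero of type $[2,2]$ (its holonomy there is a light-like translation).
\end{enumerate}
\end{known}

\section{Contracted points and completeness}\label{s:contract}

\subsection{A criterion for conformal flatness}

\begin{definition}
A point $x$ is \emph{contracted} by a sequence $f_k\in\Conf(M,[g])$ if $\|\T_xf_k\|\to\infty$ and $|\T_xf_k(o)|\asymp\|\T_xf_k\|$.
\end{definition}

\begin{proposition}\label{prop:contract}
If $x$ is contracted by $(f_k)$, then all nearby points are contracted by a subsequence, and $W=0$ near $x$.
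\end{proposition}

The limit map $F$ below, and the case where it is constant, go back to \cite{Fra12}. In the other case, plane waves show that the compactness of $M$ is needed.

\begin{proof}
Extract so that $f_k(x)\to y$ and $\T_xf_k/\|\T_xf_k\|\to\Lambda$. Then $\Lambda o\in\R_{>0}o_y$, and both $\im\Lambda$ and $(\ker\Lambda)^\perp$ are totally isotropic. If $\Lambda$ has rank $1$, put $\Delta_0=\{y\}$. If it has rank $2$, let $\Delta_0$ be a short open arc around $y$ of the null geodesic with plane $\im\Lambda$.

Call a curve from $x$ admissible if its development $c$ is such that $\Lambda c$ does not vanish and stays in the development of $\Delta_0$. The endpoints of admissible curves form an open set $\Omega\ni x$. By Lemma \ref{lem:transport}, its points are contracted, and $f_k$ converges locally in $C^1$ to a map $F:\Omega\to\Delta_0$, given along admissible curves by the ray of $\Lambda c$. It is enough to prove that $W(x)=0$.

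In \eqref{eq:weights} we have $b\to0$, and the limit of $b\beta$ is comparable to $|dF|$. Suppose $W(x)\neq0$. Then $n\geq4$, $\Lambda$ has rank $2$, and
\[
|W|\asymp|dF|^2\,|S\circ F|\quad\text{on }\Omega,
\]
where $S$ is the restriction of $W(\dot\Delta_0,\cdot,\dot\Delta_0,\cdot)$ to $\dot\Delta_0^\perp$. So $S(y)\neq0$, and after shortening $\Delta_0$, the derivative $dF$ is bounded on $\Omega$. Moreover $F$ is a submersion with light-like fibers, because $(\ker\Lambda)^\perp$ is a null plane.

We claim that $F^{-1}(y)$ is closed in $M$. Prolong an admissible curve ending on $F^{-1}(y)$ by a very short segment. Since $dF$ is bounded, $F$ stays close to $y$. So admissibility can only fail when the development reaches the circle of null rays of $\ker\Lambda$. Suppose it does. Take Minkowski coordinates $(u,z,v)\in\R\times\R^m\times\R$, with metric $2\,du\,dv+|dz|^2$, centered at the first such point and in which this circle is the $v$-axis. Then $\Lambda$ reads $(u,\,2uv+|z|^2)$ up to a linear isomorphism. Stop just before the origin and perturb, so as to end admissibly at a point with $u\neq0$, $z\neq0$. Continue by the short path $(\lambda^2u,\lambda z,v)$, $1\geq\lambda>0$. It is admissible, because the ray of $\Lambda$ is constant on it. But along it $|dF|\gtrsim1/\lambda$, a contradiction. Thus a uniform neighborhood of $F^{-1}(y)$ lies in $\Omega$, and the claim follows.

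Hence $f_k(F^{-1}(y))$ is, for large $k$, a compact light-like hypersurface in a small neighborhood of $y$. This is absurd: a function with time-like gradient has no maximum on such a hypersurface.
\end{proof}

We recover a fact from \cite{FM13}.

\begin{corollary}\label{cor:nonlinear}
At a nilpotent zero $y$ which is not linear, $\kappa(y)=0$.
\end{corollary}

\begin{proof}
Let $E^r$ be the last non-zero power of $E$. In each type, there is a null vector $p$ with $E^rp\in\R_{>0}o$. The rays of $e^{tE}p$, $t\in[0,\infty]$, traversed backwards, form a smooth arc $c_p$ from $o$ to $p$, and the length of $e^{tE}c_p$ tends to $0$. By Lemma \ref{lem:transport}, $c_p$ is the development of a curve from $y$ all of whose other points are contracted.
\end{proof}

\subsection{Complete null geodesics of zeros}

The next proof follows a scheme of \cite{FM10}.

\begin{proposition}\label{prop:photon}
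Let $y$ be a zero of $Y\in\g$ of type $[2,2]$ or $[3,3]$, and let $\Pi$ be the image of the last non-zero power of $E=A_Y(y)$. If the null geodesic $\Delta$ through $y$ with plane $\Pi$ is complete, then $M$ is complete.
\end{proposition}

\begin{proof}
As $t\to\infty$, $e^{tE}/\|e^{tE}\|$ tends to a map $\Lambda$ with image $\Pi$ and kernel $\Pi^\perp$. The null rays of $\Pi^\perp$ form the circle $\Delta_\Pi$ of rays of $\Pi$. Choose a null $p\in o^\perp\setminus\Pi$ with $\Lambda p\notin\R_{<0}o$, and let $c_0$ be the null segment from $o$ to $p$. If $c$ is any curve from $p$ avoiding $\Delta_\Pi$, then $e^{tE}(c_0*c)$ converges to a curve in $\Delta_\Pi$. The limit is a development, as $\Delta$ is complete. By Lemma \ref{lem:transport}, $c_0*c$ is the development of a curve whose endpoint is contracted. Since $\Delta_\Pi$ has codimension at least $2$, any curve from $p$ can be approximated by such a $c$. So these endpoints are dense, and $M$ is conformally flat.

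Let $\widetilde\Delta_\Pi$ be the preimage of $\Delta_\Pi$ in $\tEin$. Its complement is diffeomorphic to $\R\times\R^{n-1}$, and the preimage of this complement in $\widetilde M$ is connected and dense. We have shown that paths lift there. So the developing map is injective over this complement, hence everywhere. It is onto because $\Delta$ is complete.
\end{proof}

\subsection{Vertices}

\begin{proposition}\label{prop:vertex}
If some $Y\in\g$ has a vertex $y$, then $M$ is complete.
\end{proposition}

\begin{proof}
Write $E=o\wedge J$. The patch $D=\{\la o,\cdot\ra<0\}$ is a copy of Minkowski space, on which $e^{tE}$ is a space-like translation.

\emph{Step 1: $D$ embeds in $M$.} Fix $p_0\in D$ and let $c_{p_0}$ be as in Corollary \ref{cor:nonlinear}. For any path $c$ in $D$ from $p_0$ to $p$, the length of $e^{tE}(c_{p_0}*c)$ tends to $0$. So $c_{p_0}*c$ is the development of a curve which, after its origin, consists of contracted points. By Proposition \ref{prop:contract} and the simple connectedness of $D$, its endpoint $\Phi(p)$ and its parallel transport $u_p:\T_y\to\T_{\Phi(p)}$ depend only on $p$. The map $\Phi$ is a conformal immersion, $\Phi\circ e^{tE}=\phi^t_Y\circ\Phi$, and $u_{e^{tE}p}\to\mathrm{id}$. So $u_p$ is the transport along the orbit joining $y$ to $\Phi(p)$, and depends only on $\Phi(p)$. As $u_p$ sends the ray $p$ to $o$, the map $\Phi$ is injective.

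\emph{Step 2: the maps $u_p$ are bounded.} Let $\Omega=\Phi(D)$. A curve from $\Phi(p)$ stays in $\Omega$ as long as its development stays in the patch $u_p(D)$. All Minkowski patches of $\Ein$ are congruent under $O(2)\times O(n)$. So for every $\varepsilon>0$ there is $\delta>0$ such that any point of any patch can be joined inside it, by a path of length at most $\varepsilon$, to a point at distance at least $\delta$ from its boundary. Hence, for some uniform $\delta'>0$, every point of $\Omega$ is joined in $\Omega$ by a short path to the compact set of points whose $\delta'$-ball lies in $\Omega$. Thus $\Omega$ has finite intrinsic diameter, and the parallel family $u_p$ is bounded.

It follows that $\Phi$ and $u$ are Lipschitz. They extend to the closure of a lift of $D$ to $\tEin$, the diamond $D_0=\{(t,z):|t|\leq \mathrm{dist}(z,z_0)\}$, where $(0,z_0)$ is sent to $y$. The two tips $(\pm\pi,-z_0)$ are sent to vertices of $Y$, since $A_Y$ is parallel on $\Omega$. Note that $\Omega$ is a connected component of $\{g(Y,Y)\neq0\}$ containing a $\delta'$-ball.

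\emph{Step 3.} Repeat the construction at the new vertices, and so on. This gives maps on all the diamonds $D_j=\zeta^jD_0$, where $\zeta(t,z)=(t+\pi,-z)$. These tile $\tEin$. The intersection $D_j\cap D_{j+1}$ is a union of null segments from a common vertex. The two maps, and the two families $u$, agree there because a curve is determined by its development. We get $\Phi:\tEin\to M$. Its derivative is determined by the continuous family $u$, so it is a $C^1$ local diffeomorphism. There are finitely many sets $\Phi(D_j)$ by the last sentence of Step 2, so the image is closed, and $\Phi$ is onto. Hence $W=0$ on a dense set, so everywhere, and $\Phi$ lifts to an inverse of the developing map.
\end{proof}

\section{Conformal flatness}\label{s:flat}

\subsection{Exponential growth}

\begin{proposition}\label{prop:exp}
If $G$ is essential and some $\ad X$, $X\in\g$, has an eigenvalue $\alpha\notin i\R$, then $M$ is conformally flat.
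\end{proposition}

Let $Y\in\g\otimes\C$ be an eigenvector, $\phi^t$ the flow of $X$, and $K=\{g(X,X)=0\}$. On $M\setminus K$ the flow preserves $g_0=g/|g(X,X)|$.

The set $K$ is non-empty. Otherwise, writing $\mathcal L_Yg_0=\psi g_0$, we have $X\psi=\alpha\psi$, so the bounded function $\psi$ is zero. Then $\alpha$ is an eigenvalue of $\ad X$ on the isometry algebra of $g_0$, which must contain $\sl_2(\R)$ by Theorem \ref{thm:ASZ}. This contradicts Theorem \ref{thm:P}(1).

Since $\T\phi^t$ conjugates the nowhere vanishing section $A_Y$ to $e^{-\alpha t}A_Y$, there is $\varepsilon>0$ with
\begin{equation}\label{eq:growth}
\|\T_x\phi^t\|\gtrsim e^{\varepsilon|t|}\qquad(x\in M,\ t\in\R).
\end{equation}
Let $\mathcal C$ be the set of points contracted by some sequence $\phi^{t_k}$. It is open and invariant, and $W=0$ on $\overline{\mathcal C}$. The orbit of a point of $\mathcal C$ accumulates on $K$, because $\sigma\to-\infty$.

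\begin{lemma}\label{lem:nbhd}
The set $\overline{\mathcal C}$ is a neighborhood of $K$.
\end{lemma}

Pesin theory was brought into this subject in \cite{Pec18}. A passage from a saddle to a contracting singularity appears, for analytic metrics, in \cite{DFMPZ}.

\begin{proof}
The interior of $\overline{\mathcal C}$ is open and invariant. So it suffices to show that it contains every minimal subset of $K$.

\emph{Minimal sets without zeros.} On such a set, $\T\phi^t$ multiplies both $o$ and $A_Xo$ by $e^{-\sigma}$. They span a null plane $\Pi$, and the action on $\Pi^\perp/\Pi$ is isometric. Take an ergodic measure, and let $\chi$ be the average of $\sigma$ per unit time. By \eqref{eq:growth}, $\chi\neq0$; say $\chi<0$. The Lyapunov exponents of $d\phi^t$ on $\R X$, $X^\perp/X$ and $TM/X^\perp$ are $0,\chi,2\chi$. By the stable manifold theorem \cite{Rue} and recurrence, the measure is carried by an attracting periodic orbit. Its points are contracted, since over one period $\T\phi^t$ is scalar on $\Pi$ and its other eigenvalues have smaller modulus.

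\emph{Zeros.} Let $X(y)=0$ and $A=A_X(y)$. The real parts of the eigenvalues of $A$ are $\pm\mu_1,\pm\mu_2,0$, with $\mu_1\geq\mu_2\geq0$, and $\mu_1>0$ by \eqref{eq:growth}. Reversing time if needed, $Ao=\mu o$ with $\mu\in\{\mu_1,\mu_2\}$. If $y\notin\mathcal C$, then either $\mu<\mu_1$, or $\mu=\mu_1=\mu_2$ and $A$ has a Jordan block for $\mu_1$. In both cases $o$ lies in an invariant null plane $\Pi$ on which $A$ is not scalar and has eigenvalues $\mu,\mu_1$. Up to scale, there is a unique linear form $\lambda$ with $\lambda\circ A=\mu_1\lambda$. It vanishes on $o$ but not on $\Pi$.

The null geodesic through $y$ with plane $\Pi$ is invariant, and $y$ is an isolated zero on it. Consider one of the two orbits adjacent to $y$ in this geodesic, and a point $x$ of it close to $y$. Along this orbit $\Pi$ and $A_X$ are parallel; we identify $\T_x$ with $\T_y$ by transport. We claim that $x$ is contracted, with a limit $\Lambda$ of one of two kinds:
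\begin{itemize}
\item[(a)] $\Lambda$ has rank $1$ and kernel $\ker\lambda$;
\item[(b)] $\Lambda$ maps $\Pi$ isomorphically onto $\im\Lambda$, it maps the development of the orbit onto that of a periodic orbit, and $\Lambda^{-1}(\R\Lambda o_y)=\ker\lambda$.
\end{itemize}
If the forward orbit has finite length, transport along it is bounded, and the formula $\T_x\phi^t=\Par\circ\,e^{tA}$ gives (a).

Suppose the length is infinite. We show that $|X|$ is bounded below on the forward orbit. If not, choose times $t_j\to\infty$ at which $|X|\to0$ and $\frac d{dt}|X|\leq0$, with $\phi^{t_j}(x)\to y'$. Along the geodesic, $X$ is the projective vector field defined by $A_X|_\Pi$, whose eigenvalues are real. If the trace-free part of $A_X|_\Pi$ stays away from $0$ at the times $t_j$, then $X$ has a zero just ahead of $\phi^{t_j}(x)$, contradicting the infinite length. Otherwise we are in the Jordan case, and $A_X(y')$ is the scalar $\mu_1$ on a null plane containing $o$. Then $y'$ is contracted, so $A_X$ is parallel near $y'$, and $A_X(y')$ is conjugate to $A$. This is again a contradiction.

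So the orbit accumulates on a minimal subset of $K$ without zeros, which has to be an attracting periodic orbit. By the proof of Proposition \ref{prop:contract}, $x$ is contracted towards a point $y'$ of it, and $\Lambda A=A_X(y')\Lambda$. As $X(y')\neq0$, the vectors $\Lambda o_x$ and $\Lambda Ao_x$ are independent. A form on $\im\Lambda$ killing $\Lambda o_y$ pulls back to a $\mu_1$-eigenform of $A$. This gives (b).

Now take a Minkowski chart centered at $o_y$ in which $\lambda$ is a linear coordinate. Consider the broken lines made of a short non-trivial segment in $\Pi$, followed by a short segment in a level set of $\lambda$. They are developments of curves from $y$ whose endpoints are dense near $y$. Start them instead from the point $x$ of the corresponding orbit. By (a) or (b), Lemma \ref{lem:transport} applies, so their endpoints are in $\mathcal C$.
\end{proof}

\begin{lemma}\label{lem:stable}
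Let $O$ be an invariant open set with $\overline O\cap K=\emptyset$. Then $\overline O$ lies in an open set with the same two properties.
\end{lemma}

\begin{proof}
On $\overline O$ the splitting of $\T$ given by $g_0$ is invariant. By \eqref{eq:growth}, the singular values of $d\phi^t$ are comparable to $(\beta,1,\dots,1,\beta^{-1})$ with $\beta\gtrsim e^{\varepsilon|t|}$. A uniform exponential gap between singular values implies a dominated splitting \cite[Thm.~A]{BG}. So there are continuous invariant line fields $E^s$ and $E^u$ on $\overline O$, uniformly contracted and expanded. They are null. On the space-like bundle $E^c=(E^s\oplus E^u)^\perp$, the maps $d\phi^t$ are uniformly bounded.

The exponential map of $g_0$ commutes with the flow. If $x\in O$ is recurrent and $\xi\in E^s_x$ is small, the orbit of $\exp\xi$ accumulates at $x$, so $\exp\xi\in O$. Recurrent points are dense in $O$, which has finite $g_0$-volume. Hence $\exp\xi\in\overline O$ for all $x\in\overline O$ and small $\xi\in E^s_x$, and likewise for $E^u$.

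From $x\in\overline O$, exponentiate successively small vectors of $E^s$, $E^u$ and $E^c$. In continuous trivializations, this is a continuous map $T_xM\to M$ which is differentiable at $0$ with derivative the identity. By a degree argument, its image contains a neighborhood of $x$. The orbit of a point of this image stays as close to $\overline O$ as we wish, since $d\phi^t|_{E^c}$ is bounded. So the saturation of a small neighborhood of $\overline O$ is the required set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
Let $O_{\max}$ be the union of all sets $O$ as in Lemma \ref{lem:stable}. It is disjoint from $\mathcal C$, so its closure misses $K$ by Lemma \ref{lem:nbhd}. By Lemma \ref{lem:stable} it is closed, hence empty because $K\neq\emptyset$. But $\{W\neq0\}$ is one of the sets $O$, by Lemma \ref{lem:nbhd} again.
\end{proof}

\subsection{Non-abelian nilradical}

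\begin{proposition}\label{prop:heis}
If $G$ is essential, with compact Levi factor and non-abelian nilradical, then $M$ is complete.
\end{proposition}

\begin{proof}
Take $X,Y,Z$ as in Theorem \ref{thm:P}(2). The zeros of $Z$ of type $[2,2]$ are those where $A_Z^2=0$, so they form a compact set. At such a zero, $A_Z=o\wedge\xi$ with $\xi$ null, and the null geodesic $\Delta$ tangent to $\xi$ consists of such zeros. The field $Z$ has trivial $1$-jet there. Its quadratic part is, up to sign, $w\mapsto g(\xi,w)w-\frac12g(w,w)\xi$, which vanishes only on $\R\xi$. So $Z$ has no other zeros near a segment of $\Delta$, and $\Delta$ is closed.

By Corollary \ref{cor:nonlinear} and \eqref{eq:A}, the sections $A_X,A_Y$ and $E=A_Z$ are parallel along $\Delta$ and span a Heisenberg algebra $\mathfrak h\subset\z(E)$ with center $\R E$. It commutes with the holonomy $\gamma$ of $\Delta$. Let $\Pi=\im E$. If $\gamma|_\Pi\in\SL(\Pi)$ is elliptic or $\pm\mathrm{id}$, then $\Delta$ is complete and Proposition \ref{prop:photon} applies. We exclude the other possibilities, using \S\ref{ss:nilp}.

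If $\gamma|_\Pi$ is hyperbolic, the logarithm $B$ of the hyperbolic part of $\gamma$ is conjugate into $\sl(\Pi)$. Then $\mathfrak h\subset\R B\oplus\so(m)\oplus\R E$, which is absurd.

If $\gamma|_\Pi$ is parabolic, let $B$ be the logarithm of the unipotent part of $\gamma$. Up to conjugacy, $B=B_0+I_2\wedge a+cE$, where $a\in\R^m$ and $B_0\in\sl(\Pi)$ sends $I_2$ to $I_1$ and $I_1$ to $0$. Subtracting multiples of $B$ from $A_X$ and $A_Y$, we may assume they have no component on $\sl(\Pi)$. Commutation with $B$ then excludes a component on $I_2\wedge\R^m$. So they lie in $(\so(m)\ltimes(I_1\wedge\R^m))\oplus\R E$, whose derived algebra does not contain $E$.
\end{proof}

\subsection{Euclidean motions}

\begin{proposition}\label{prop:euclid}
Suppose that $X,Y_1,Y_2\in\g$ are non-zero and satisfy
\[
[X,Y_1]=Y_2,\qquad [X,Y_2]=-Y_1,\qquad [Y_1,Y_2]=0.
\]
Then $M$ is conformally flat. Moreover, either $M$ is complete, or $A_{Y_i}=I\wedge J_i$, with $I$ null and $\Span(J_1,J_2)$ a space-like plane in $I^\perp$.
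\end{proposition}

Let $\vv=\Span(Y_1,Y_2)$ and $A_i=A_{Y_i}$. For $Y\in\vv$, put $Y'=[X,Y]$. Then
\begin{equation}\label{eq:shear}
(\phi^t_Y)_*X=X+tY'.
\end{equation}
So the characteristic polynomial of $A_X+tA_{Y'}$ is bounded in $t$ at every point. Hence $A_Y$ is everywhere nilpotent for all $Y\in\vv$. Define
\[
q_{ij}=g(Y_i,Y_j),\qquad s=\Big(\sum q_{ij}^2\Big)^{1/4},\qquad K=\{s=0\}.
\]
On $M\setminus K$, the metric $g_0=g/s^2$ is invariant under $X$ and $\vv$, and
\begin{equation}\label{eq:drift}
Y\cdot g_0(X,Y')=-g_0(Y',Y'),
\end{equation}
the right side being constant along the orbits of $Y$. If $K$ were empty, this would force all elements of $\vv$ to be null everywhere, which is absurd. So $K\neq\emptyset$. At each point of $K$ some non-zero $Y\in\vv$ vanishes, as $g$ is Lorentzian.

\subsubsection{Reduction to linear zeros}

Let $y$ be a linear zero of $Y$, with $A_Y(y)=I\wedge J$. Choose a null $o^*\perp I,J$ with $\la o,o^*\ra=1$. For small $w\in\{o,o^*\}^\perp$, let $\exp w$ be the endpoint of the curve with development $o+tw-\frac{t^2}2\la w,w\ra o^*$, $t\in[0,1]$. This is a chart near $y$. The transport of the final vector is a multiple of $o$, which defines a metric $\hat g\in[g]$ on the chart. In suitable coordinates $w=(u,z,v)$, with $\hat g_y=2\,du\,dv+|dz|^2$ and $I=\partial_v$, the maps $N_t=e^{tA_Y(y)}$ read
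\[
N_t(u,z,v)=(u,\ z+tu\,e_1,\ v-tz_1-t^2u/2).
\]
Whenever $w$ and $N_tw$ are both small, \emph{however large $t$ is}, we have $\phi_Y^t(\exp w)=\exp(N_tw)$, and $\phi^t_Y$ is $\hat g$-isometric there. In particular the zeros of $Y$ near $y$ form the connected submanifold $\{u=z_1=0\}$. By \eqref{eq:A}, they all have type $[3]_+$.

Now let $y$ be a zero of $Y\in\vv\setminus\{0\}$ which is not linear, and $E=A_Y(y)$. By Corollary \ref{cor:nonlinear} and \eqref{eq:A}, the plane $\Span(A_1,A_2)$ at $y$ lies in $\z_+$, and all its non-zero elements have the type of $E$. This rules out three types. In type $[2,2]$, a pencil of decomposable bivectors has a common factor, which would give a totally isotropic $3$-space. In type $[3]_-$, the Lorentzian space $I^\perp/I$ would contain a negative definite plane. In type $[5]$, the plane would contain a non-zero element of cube zero.

If there is a vertex, $M$ is complete by Proposition \ref{prop:vertex}. Suppose there is none, and $y$ has type $[3,3]$. By the above, the zeros of $Y$ of this type form a compact set. It contains the null geodesic $\Delta$ with plane $\Pi=\im E^2$. The formula $|A_Y^2a|^2=\la A_Ya,A_Ya\ra$ defines a parallel Euclidean norm on $\Pi$ along $\Delta$. By compactness, it is uniformly equivalent to the auxiliary norm. So $o$ turns in $\Pi$ at a speed bounded below, $\Delta$ is complete, and so is $M$ by Proposition \ref{prop:photon}.

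From now on, we assume that all zeros of non-zero elements of $\vv$ are linear.

\begin{lemma}\label{lem:K}
\ 
\begin{enumerate}
\item $K$ is a closed light-like hypersurface. Near $K$, the function $s$ is locally the absolute value of a smooth submersion.
\item At each point of $K$, we have $A_i=I\wedge J_i$ with $J_i\perp I$ and $\sum\la J_i,J_j\ra^2>0$. The tractor $I\in o^\perp$ projects to a generator $\ell$ of $TK^\perp$, and $Y_1,Y_2\in\R\ell$.
\item If $n\geq4$, then $W(\ell,\xi,\ell,\xi')=0$ for $\xi,\xi'\in TK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in K$ and $Y(y)=0$, with $A_Y(y)=I\wedge J$. By \eqref{eq:A}, $A_{Y'}(y)\in\z_+=I\wedge I^\perp$. So $A_i=I\wedge J_i$, and $A_io\in\R I$. Since $q_{ij}=\la A_io,A_jo\ra$ and $\kappa$ kills $o$, we get $dq_{ij}=0$ at every point of $K$.

We now use approximately stable vectors, as in \cite{Zeg99}, in the chart above. For $w=(0,z,v)$, put $w_t=(-2z_1/t,z,v)$. Then $w_t\to w$, and $N_tw_t$ converges to $w$ with the sign of $z_1$ changed. The same construction applies to vectors $\xi\in\ker du$. Also $\ell_t=-2t^{-2}N_{-t}\partial_u$ tends to $\partial_v$, while $N_t\ell_t\to0$. The invariance of $\hat g$ gives $\hat g_w(\partial_v,\xi)=0$. So $\{u=0\}$ is light-like with normal $\partial_v$. The invariance of $W_y$ gives (3) in the same way.

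Since $N_tY'(w_t)=Y'(N_tw_t)$ is bounded, $Y'$ is tangent to $\{u=0\}$. By \eqref{eq:shear}, $\hat g(X-tY',X-tY')$ is bounded at $w_t$, so $Y'(w)$ is null. Thus $Y$ and $Y'$ are multiples of $\partial_v$ on $\{u=0\}$, which therefore lies in $K$. By the first paragraph, $q_{ij}=u^2c_{ij}$ with $c_{ij}$ smooth. Finally $\hat g(Y,Y)=u^2+O(|w|^3)$, so the $c_{ij}(y)$ are not all zero. This gives (1) and (2).
\end{proof}

As $X$ is tangent to $K$, the function $g(X,Y')$ vanishes on $K$. So it is $O(s)$, that is,
\begin{equation}\label{eq:decay}
s\,|g_0(X,Y')|\lesssim1 .
\end{equation}

\subsubsection{A flat light-like surface}

Suppose that $W(x)\neq0$ for some $x\notin K$; we look for a contradiction. Choose $Y\in\vv$ such that neither $Y$ nor $Y'$ is null at $x$, and let $\phi^t$ be its flow. By \eqref{eq:drift} and \eqref{eq:decay}, $s\circ\phi^t\lesssim1/t$ uniformly near $x$.

Take $t_k\to\infty$ with $y_k=\phi^{t_k}(x)\to y\in K$, and put $s_k=s(y_k)$. There are $g_0$-null frames $(U_k,e_{i,k},V_k)$ at $x$, converging to $(U,e_i,V)$, whose images have norms comparable to $(s_k\beta_k,s_k,s_k/\beta_k)$.

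\begin{lemma}
We have $s_k\beta_k\to\infty$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{eq:weights} and after extraction, $n\geq4$ and $d\phi^{t_k}U_k$ tends to a null vector $U'\neq0$ with $W_y(U',\cdot,U',\cdot)\neq0$ on $U'^\perp$. By Lemma \ref{lem:K}(3), $U'$ is transverse to $K$. Follow the null geodesic with velocity $\pm d\phi^{t_k}U_k$ away from $K$. The function $s$ grows linearly in the $g$-affine parameter $\rho$. So it reaches a fixed $\delta>0$ at a $g_0$-affine time $\int(s_k/s)^2d\rho=O(s_k)$. Thus $\phi^{t_k}$ sends points converging to $x$ into $\{s\geq\delta\}$, a contradiction.
\end{proof}

Let $\nabla^0$ be the Levi-Civita connection of $g_0$. Let $\gamma(v)$ be the maximal $g_0$-geodesic with initial velocity $V$, and extend the frame by parallelism.

\begin{lemma}\label{lem:gamma}
Along $\gamma$, we have $g_0(Y_i,V)=0$, $\nabla^0_VY_i=0$ and $\kappa(V,Y_i)=0$. The components $W_j$ vanish for $j\leq0$, those of weight $1$ are constant, and those of weight $2$ are affine in $v$.
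\end{lemma}

\begin{proof}
The Christoffel symbols of $g_0$ are $O(1/s)$, and their derivatives are $O(1/s^2)$. Fix a compact interval of the domain of $\gamma$, and let $\gamma_k$ be the geodesic with initial velocity $V_k$. Its image under $\phi^{t_k}$ has initial speed $o(s_k^2)$. So on this interval the image stays where $s\asymp s_k$, with bounded parallel transport. Hence the images of the parallel frames of $\gamma_k$ have norms $O(s_k\beta_k)$, $O(s_k)$, $O(s_k/\beta_k)$. We evaluate invariant tensors on these images and let $k\to\infty$.

The $r$-th derivative of $W_j$ along $\gamma_k$ is $O(s_k^d\beta_k^{j-r})$ for $r\leq2$. It tends to $0$ if $r\geq j$, which gives the last statement.

The tensors $g_0(Y_i,\cdot)$ and $g_0(\nabla^0Y_i,\cdot)$ are $O(s^{-2})$ and $O(s^{-3})$. On $V_k$ and $(V_k,e_{l,k})$ respectively, they are $O(1/s_k\beta_k)$. So $Y_i\perp V$ and $\nabla^0_VY_i=c_iV$. The Schouten tensor $P_0$ of $g_0$ is $O(s^{-2})$, so $P_0(V,\cdot)=0$ on $V^\perp$. By \eqref{eq:killing}, $c_i$ is an eigenvalue of the nilpotent $A_i$, hence $c_i=0$.

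The Cotton tensor $C_0$ of $g_0$ differs from that of $g$ by a contraction of the Weyl tensor with $ds/s$. So it is $O(1/s)$, and its components of weight $\leq0$ vanish along $\gamma$. The components of $\kappa(V,Y_i)$ involve only weights $\leq0$, so they vanish.
\end{proof}

Consider the surface $\Psi(t,v)=\phi^t(\gamma(v))$, with tangent fields $Y$ and $V=\partial_v\Psi$. By invariance, $V$ is $\nabla^0$-parallel along $\Psi$, $\kappa(V,Y)=0$, and $g_0(Y,Y)$, $g_0(Y',Y')$ are positive constants.

\begin{lemma}\label{lem:surface}
The geodesic $\gamma$ is defined on $\R$. Along $\Psi$, uniformly in $v$, we have $|V|\lesssim s^2$, and $s\lesssim1/t$ for large $t$.
\end{lemma}

\begin{proof}
Put $a=|V|/s^2$. The non-zero components $W_j$ of lowest weight do not depend, up to $O(m)$, on how $V$ is completed to a $g_0$-null frame. Complete it to one with norms comparable to $(1/a,s,as^2)$. If $W_1\neq0$, then \eqref{eq:weights} gives $1\lesssim s/a$. If $W_1=0$, it gives $|W_2(v)|\lesssim a^{-2}$.

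So $a$ is bounded, except possibly near the unique zero $v_0\neq0$ of $W_2$, where $1/a\gtrsim|v-v_0|^{1/2}$. But $V/s^2$ is the velocity of a $g$-geodesic, so $1/a$ is uniformly Lipschitz in $v$. Comparing with a parameter at a small fixed distance from $v_0$, we see that $a$ is bounded near $v_0$ as well. The bound $|V|\lesssim s^2$ keeps $\dot\gamma$ in a compact subset of $T(M\setminus K)$ in finite time, so $\gamma$ is defined on $\R$.

Since $X$ and $Y'$ are Killing fields and $\nabla^0_VY'=0$,
\[
V\cdot g_0(X,Y')=-g_0(\nabla^0_{Y'}X,V)=g_0(\nabla^0_VY',X)-g_0([Y',X],V)=0 .
\]
The last estimate now follows from \eqref{eq:drift} and \eqref{eq:decay}.
\end{proof}

\subsubsection{End of the proof of Proposition \ref{prop:euclid}}

Passing to a double cover, fix a time-like vector field $\tau$ on $M$. Put $b=|g(\tau,V)|/s$. By Lemma \ref{lem:surface},
\begin{equation}\label{eq:b}
b\lesssim s\lesssim 1/t .
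\end{equation}
Let $c(t)=\Psi(t,v(t))$ be a curve orthogonal to $\tau$, so that $v'=-g(\tau,Y)/g(\tau,V)$. Since $g(\dot c,\dot c)=g(Y,Y)$, we have $|\dot c|\asymp s$. From $\nabla^0_{\dot c}V=0$ and $g(\dot c,V)=0$, we get that $\nabla^g_{\dot c}(V/s)$ is a multiple of $\dot c$. Therefore
\begin{equation}\label{eq:logb}
(\log b)'=\frac{g(\nabla^g_{\dot c}\tau,V)}{g(\tau,V)} .
\end{equation}
In particular $\log b$ and $\log s$ have bounded derivatives. As $|v'|\lesssim1/bs$, the curve $c$ is defined for all $t$.

Let $(y,\ell,e)$ be any limit of $(c,\,V/|V|,\,\dot c/|\dot c|)$ as $t\to\infty$. Then $y\in K$. The whole geodesic $\Psi(t,\cdot)$ lies in $\{s\lesssim1/t\}$, so $\ell$ is not transverse to $K$: it generates $T_yK^\perp$. Also $\kappa(\ell,e)=0$. So $\nabla_eA_i=0$, by \eqref{eq:A} and Lemma \ref{lem:K}(2).

View $\tau$ as a tractor by means of $g$, and consider the smooth function
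\[
\Theta=\sum_{i,j}\la A_i\tau,A_j\tau\ra^2 .
\]
At $y$ we have $\la A_ip,A_jp'\ra=\la I,p\ra\la I,p'\ra\la J_i,J_j\ra$ for all tractors $p,p'$. So $\Theta>0$ on $K$, and since $e\perp\tau$,
\[
d\log\Theta(e)=4\,\frac{\la I,\nabla_e\tau\ra}{\la I,\tau\ra}=4\,\frac{g(\nabla^g_e\tau,\ell)}{g(\tau,\ell)} .
\]
This holds for every limit. Comparing with \eqref{eq:logb}, we obtain along $c$
\[
\big(\log b-\tfrac14\log\Theta\big)'=o(|\dot c|)=o(1/t).
\]
As $\log\Theta$ is bounded near $K$, we get $\log b=o(\log t)$, which contradicts \eqref{eq:b}.

So $M$ is conformally flat. All non-zero elements of $\Span(A_1,A_2)$ then have the same type, and the last assertion follows from Lemma \ref{lem:K}(2). \qed

\subsection{Proof of Theorem \ref{thm:rigid}(1)}\label{ss:three}

Let $G$ be essential and $\g$ not of compact type. If Proposition \ref{prop:exp} does not apply, all the $\ad X$ have imaginary eigenvalues, and the Levi factor is compact. If Proposition \ref{prop:heis} does not apply either, the nilradical $\n$ is abelian. Were all the $\ad X|_\n$ nilpotent, the radical would equal $\n$ and be central, and $\g$ would be of compact type. So some $\ad X$ has the eigenvalue $i$ on $\n$, and Proposition \ref{prop:euclid} applies. \qed

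\section{Global geometry}\label{s:global}

In this section $M$ is conformally flat with holonomy group $\Gamma$, and we identify $\g$ with $\z(\Gamma)$.

\subsection{Holonomy fixing a degenerate plane}

A \emph{boost} is a non-trivial element of a subgroup $SO_0(1,1)<O(2,n)$ acting on a Lorentzian plane and fixing its orthogonal.

\begin{proposition}\label{prop:hopf}
Let $I\neq0$ be null and $J\perp I$ a unit space-like vector. Suppose that every element of $\Gamma$ sends $(I,J)$ to $\pm(I,J)$. If $M$ is not complete, then $\pi_1(M)$ has an infinite cyclic subgroup of index at most $2$. The holonomy $\gamma$ of its generator preserves the time orientation. Either the hyperbolic part of $\gamma$ is a boost, or the logarithm of its unipotent part has type $[3]_-$ or $[5]$.
\end{proposition}

Hopf manifolds illustrate the first case. For the second, compare the study of unipotent holonomy in \cite{LM}.

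Passing to a double cover, $I$ and $J$ are parallel tractors. Put $s=\la I,o\ra$, $h=\la J,o\ra$ and $Y=I\wedge J\in\g$. By Proposition \ref{prop:vertex}, $Y$ has no vertex. On $\{s\neq0\}$ we have $Y\cdot(h/s)=1$, so $L=\{s=0\}$ is not empty. It is a closed light-like hypersurface. Along it $I,J,o$ are independent, so $ds$ and $dh$ are independent along $\Sigma=\{s=h=0\}$. On $L$ we have $|Y|\asymp|h|$.

Write $\R^{2,n}=\Span(I,I^*)\oplus\R J\oplus\R^{1,m}$, with $I^*$ null and $\la I,I^*\ra=1$. The stabilizer of $(I,J)$ is the Poincar\'e group of $\R^{1,m}$; we write its elements $(R,b):p\mapsto Rp+b$.

Let $L^+$ be a component of $L\setminus\Sigma$. On its universal cover, $o/h=J+\nu-vI$, with $\nu$ in a sheet $\Hy^m$ of $\{\la\nu,\nu\ra=-1\}$. We view $(\nu,v)$ as the hyperplane $\{\la p,\nu\ra=v\}$. This gives an equivariant local diffeomorphism from $\widetilde{L^+}$ to the space $\mathcal H=\Hy^m\times\R$ of space-like affine hyperplanes of $\R^{1,m}$, in which $Y=\partial_v$.

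Fix a space-like complement to the null direction in $TL$, and call its integral curves horizontal. The hyperbolic metric pulls back to $g/h^2$. So a horizontal lift of a unit speed path of $\Hy^m$ has speed $\asymp|h|$, and it exists in $L^+$ for all time. As $Y$ is complete on $L^+$, all paths of $\mathcal H$ lift. Hence
\[
L^+=\Gamma^+\backslash\mathcal H,
\]
where $\Gamma^+\simeq\pi_1(L^+)$ is a subgroup of the orthochronous Poincar\'e group acting freely and properly on $\mathcal H$.

\begin{lemma}\label{lem:cyclic}
The group $\Gamma^+$ is infinite cyclic, and its generator is as in Proposition \ref{prop:hopf}.
\end{lemma}

\begin{proof}
\emph{A coarsely invariant curve.} On the compact manifold $L$, choose a smooth tractor $Z$ with $\la Z,I\ra=1$ and $\la Z,J\ra=\la Z,o\ra=0$. It develops to $I^*+z$ modulo $I$, where $z:\mathcal H\to\R^{1,m}$ is equivariant and
\[
\la z(\nu,v),\nu\ra=v .
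\]
Let $|p|_\nu^2=\la p,p\ra+2\la p,\nu\ra^2$, a Euclidean norm. Since $\nabla Z$ is bounded and $\la p,\nu\ra=\la p,o\ra/h$, we have $|dz(\xi)|_\nu\lesssim|\xi|/|h|$. Apply this to $Y$ and to horizontal lifts. Each map $z(\nu,\cdot)$ is Lipschitz, and the curves $\mathcal Z_\nu=z(\nu,\R)$ lie at finite Hausdorff distance from each other, locally uniformly in $\nu$.

Fix $\mathcal Z=\mathcal Z_{\nu_0}$. For each $\nu$ and each bounded neighborhood of $\mathcal Z$, there is thus a constant $C$ such that on this neighborhood
\begin{equation}\label{eq:causal}
|p-p'|\leq C\big(|\la p-p',\nu\ra|+1\big).
\end{equation}
Call $w$ \emph{asymptotic} if $w=\lim p_k/|p_k|$ for points $p_k\to\infty$ at bounded distance from $\mathcal Z$. Such vectors exist. By \eqref{eq:causal}, $w$ is orthogonal to no $\nu$, so it is causal. If $(R,b)\in\Gamma^+$, the points $Rp_k+b$ also stay at bounded distance from $\mathcal Z$. So $Rw-w$ is causal or zero. By the reverse Cauchy--Schwarz inequality, $Rw\in\R w$. \emph{Thus every asymptotic vector spans a $\Gamma^+$-invariant causal line.} There are three cases.

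\emph{(i) The linear parts fix some $\nu\in\Hy^m$.} Then $\Gamma^+$ acts freely and properly by translations on $\{\nu\}\times\R$, so it is cyclic.

\emph{(ii) They preserve a null line $\R w$, and some $\gamma=(R,b)$ has $Rw=\lambda w$, $\lambda<1$.} Let $w'$ be the other null eigenvector of $R$, and choose the origin so that $Rb=b$. For $\delta=(S,d)\in\Gamma^+$, the linear parts $S_k$ of $\delta_k=\gamma^k\delta\gamma^{-k}$ are bounded as $k\to+\infty$. So the translation parts $R^kd+k(b-S_kb)$ stay at bounded distance from $\mathcal Z$. If they are unbounded, any limit direction is $\pm w'$ or space-like; being asymptotic, it is $\pm w'$, and $\R w'$ is $\Gamma^+$-invariant. If they are bounded, two of the $\delta_k$ coincide, and $\delta$ commutes with a power of $\gamma$. In all cases $S$ preserves $\R w'$.

So $\Gamma^+$ preserves a geodesic of $\Hy^m$. It acts freely and properly on the part of $\mathcal H$ above it, which is the space of space-like lines of $\R^{1,1}$. The translations of $\R^{1,1}$ that it contains form a discrete group normalized by a boost. This group is trivial or a lattice. A lattice contains a space-like vector, which fixes a space-like line. So the group is trivial, and $\Gamma^+$ is abelian and fixes a point of $\R^{1,1}$. It is a discrete group of boosts, hence cyclic.

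\emph{(iii) They fix a null vector $w$.} Then $w$ is a parallel section of $\{I,J\}^\perp/I$ over the compact manifold with boundary $\overline{L^+}$. The function $\psi=\la w,o\ra=h\la w,\nu\ra$ vanishes exactly where $o\in\Span(w,I)$. This set is a finite union of closed null geodesics of the boundary. On $\{|\la w,\nu\ra|<\varepsilon\}\times\R$ we have $|\psi|\lesssim\varepsilon$. The quotient of this set by $\Gamma^+$ is connected and carries all of $\pi_1(L^+)$. For small $\varepsilon$ it lies in a tubular neighborhood of one of these geodesics. So $\Gamma^+$ is generated by the holonomy $(R,b)$ of that geodesic. The latter develops into the line $\{w-vI\}$, on which its holonomy must act non-trivially. This means that $\la b,w\ra\neq0$.

So $\Gamma^+$ is cyclic. It is torsion-free since it acts freely on $\mathcal H$, and non-trivial by (iii). Let $\gamma=(R,b)$ be a generator. If $R$ is loxodromic, the hyperbolic part of $\gamma$ is a boost. If $R$ is parabolic and fixes the null vector $w$, then $\la b,w\ra\neq0$ gives type $[5]$. If $R$ is elliptic, arrange $Rb=b$. Then $b$ is causal by freeness, and it is not null by (iii) applied to $w=b$. This gives type $[3]_-$.
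\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hopf}]
The flow of $Y$ retracts each component $\Omega$ of $M\setminus L$ onto any level set of $h/s$ in $\Omega$. For small $\varepsilon\neq0$, we have $\{h/s=1/\varepsilon\}=\{s=\varepsilon h\}\setminus\Sigma$. The hypersurface $\{s=\varepsilon h\}$ is obtained from $L$ by a small transverse isotopy preserving the sign of $h$. Therefore, for each sign of $h$, exactly one component of $L\setminus\Sigma$ with that sign is adjacent to $\Omega$, and pushing it into $\Omega$ is a homotopy equivalence.

By Lemma \ref{lem:cyclic}, $L^+$ is not compact. So the component $L_0\supset L^+$ of $L$ meets $\Sigma$, and $h$ takes both signs on it. Hence the two components $\Omega_\pm$ of $M\setminus L$ adjacent to $L_0$ have no other boundary, and $M=\Omega_+\cup L_0\cup\Omega_-$. By van Kampen's theorem, $\pi_1(L^+)\to\pi_1(M)$ is onto. It is injective, since the holonomy of $L^+$ is faithful.
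\end{proof}

\subsection{A resonant case}

\begin{lemma}\label{lem:resonant}
Suppose that $M$ is not complete, and that $X,Y\in\g$ satisfy $[X,Y]=Y$, with $X$ $\R$-split and $Y$ of type $[2,2]$. Then $Y$ belongs to a subalgebra $\sl_2(\R)\subset\g$.
\end{lemma}

\begin{proof}
Let $\Pi=\im Y$. By \S\ref{ss:nilp}, it suffices to conjugate $\Gamma$ into $Z_0=\SL(\Pi)\times O(m)$, that is, to find a $\Gamma$-invariant null plane dual to $\Pi$. We may take $Y=I_1\wedge I_2$, and $X$ diagonal in a basis $(I_1,I_2,I_1^*,I_2^*)$ of $\R^{2,2}$ and zero on $\R^m$. Its eigenvalues $a_1,a_2$ on $\Pi$ satisfy $a_1+a_2=1$. On $\z_+$, its eigenvalues are $a_1,a_2,1$. If $a_1a_2\neq0$, the centralizer of $\{X,Y\}$ lies in $Z_0$ and we are done.

Let then $a_1=1$, $a_2=0$. Each element of $\Gamma$ multiplies $I_1,I_1^*,I_2$ by scalars $\lambda^{-1},\lambda,\lambda$. So $\Gamma$ acts trivially on the projective line of $\Pi'=\Span(I_1^*,I_2)$.

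Suppose the compact curve $\{o\in\Pi'\}\subset M$ is not empty. It covers this projective line, so it contains a point where $o\in\R I_2$. This point lies on a closed null geodesic $\Delta\subset\{o\in\Pi\}$. The holonomy of $\Delta$ fixes the line $\R I_2$, but has no fixed point in the developed image of $\Delta$. So it shifts the lifts of that line, and $\Delta$ is complete. This contradicts Proposition \ref{prop:photon}.

Hence $[\la I_1^*,o\ra:\la I_2,o\ra]$ defines a submersion $M\to\R P^1$. Let $Q$ be a component of the fiber $\{\la I_1^*,o\ra=0\}$. Then $\pi_1(Q)$ is normal in $\pi_1(M)$. Write $o$ as a multiple of $uI_1^*+I_2^*+z-\frac12|z|^2I_2$. This models $Q$ on $\R\times\R^m$, with holonomy maps
\[
(u,z)\mapsto(\lambda^2u,\lambda Rz+b),\quad R\in O(m),\qquad\text{and}\qquad X=-u\,\partial_u .
\]
We show that they have a unique common fixed point in $\R^m$, in analogy with \cite{Fri}.

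Each component $Q'$ of $\{u\neq0\}$ carries the upper half-space metric with height $\sqrt{|u|}$, which is complete as $Q$ is compact. So $Q'$ is a quotient of $\Hy^{m+1}$ by a torsion-free discrete group fixing $\infty$. The hypersurface $\{u=0\}$ repels the flow of $-X$, whose forward orbits therefore stay in compact subsets of $Q'$. Since $|u|\to\infty$ along them, $u$ is not single-valued on $Q'$. So the group contains a loxodromic element. Being discrete, it is cyclic, and has a unique fixed point $z_0\in\R^m$.

A component of $\{u=0\}$ is a closed manifold, so it does not immerse in $\R^m$, and its holonomy is non-trivial. Hence $z_0$ is the same on its two sides. It follows that $z_0$ is the unique fixed point of $\pi_1(Q)$, and it is fixed by $\Gamma$. The corresponding null line spans with $I_1^*$ the required plane.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}(2)}

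It follows from Proposition \ref{prop:hopf} and the next statement.

\begin{proposition}\label{prop:dichotomy}
Under the hypotheses of Theorem \ref{thm:rigid}(2), either $M$ is complete, or $\Gamma$ preserves up to sign a pair $(I,J)$ as in Proposition \ref{prop:hopf}.
\end{proposition}

\begin{proof}
Assume that $M$ is not complete. By \S\ref{ss:three}, we are in the situation of Proposition \ref{prop:euclid} or of Proposition \ref{prop:exp}.

In the first, $Y_i=I\wedge J_i$, and $Y_1^2$ is a non-zero multiple of $I\otimes I$. As $e^{t\ad X}$ is periodic on $\vv$, we get $XI=0$. So the space-like vector $XJ_1$ depends only on $J_1$ modulo $I$, and $\Gamma$ preserves $(I,XJ_1)$ up to sign.

In the second, $\g$ is algebraic, so it contains pairs $(X,Y)$ with $X$ $\R$-split and $[X,Y]=Y\neq0$. Such a $Y$ is nilpotent, and $X$ is conjugate under $Z_+$ to $H/2$ plus an $\R$-split element of the Lie algebra of $Z_0$. In types $[3]_-$, $[3,3]$ and $[5]$, the centralizer of $\{X,Y\}$ is therefore compact. Then $\Gamma$ preserves a Riemannian metric on $\Ein$, and $M$ is complete, which is excluded. If $Y=I\wedge J$ has type $[3]_+$, then $XI=I$, and there is a unique choice of $J$ in its class modulo $I$ with $XJ=0$. This pair $(I,J)$ is as required.

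It remains to exclude that $Y$ has type $[2,2]$ in all such pairs. In that case, Lemma \ref{lem:resonant} gives $\s\simeq\sl_2(\R)$ with $Y\in\s\subset\g$. As an $\s$-module,
\[
\so(2,n)=\s\oplus\big(\sl(\Pi)\oplus\so(m)\big)\oplus\big(\R^2\otimes\Pi\otimes\R^m\big).
\]
The highest weight vectors $I_1\wedge a+I_2\wedge a'$ of the last summand have non-zero square, so $\g$ does not meet it. Thus $\g=\s\oplus\g'$ with $\g'\subset\sl(\Pi)\oplus\so(m)$. If the projection of $\g'$ to $\sl(\Pi)$ had dimension at least $2$, then $\g'$ would contain a pair $(X',Y')$ as above. The pair $(H/2+X',Y+Y')$ would have $(Y+Y')^2\neq0$. So $\g'$ is of compact type, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{thm:class}: the list of conformal algebras}\label{s:proof}

Say that a Lie algebra is \emph{listed} if it has the form $\s\oplus\cc$ of Theorem \ref{thm:class}.

\subsection{Centralizers of single elements}

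\begin{lemma}\label{lem:central}
Let $\gamma\in O(2,n)$ preserve the time orientation. Then $\z(\gamma)$ is listed. If $\gamma$ is as in Proposition \ref{prop:hopf}, then $\s$ is $0$, $\so(1,k)$ or $\so(k)\ltimes\R^k$. Every $\s$ in items (2)--(4) arises for some $n \geq 3$ and some $\gamma$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_e\gamma_he^E$ for the Jordan decomposition. If $\gamma_h=1$, conjugate $\gamma_e$ into $SO(2)\times O(n)$. The time-like plane lies in one isotypic component, so $\z(\gamma_e)$ is $\so(2,k)$ or $\uu(1,k)$, up to a summand of compact type. If $\gamma_h\neq1$, then $\z(\gamma_h)$ is $\R^2\oplus\so(m)$, $\mathfrak{gl}_2(\R)\oplus\so(m)$, or, for a boost, $\R\oplus\so(1,n-1)$.

In all cases $\z(\gamma_e\gamma_h)=\mathfrak l\oplus\cc$, with $\cc$ of compact type and $\mathfrak l$ equal to $0$, $\so(1,k)$, $\su(1,k)$ or $\so(2,k)$. Only the first two occur if $\gamma_h\neq1$. We have $E\in\mathfrak l$, and for $E\neq0$ its centralizer in $\mathfrak l$ is:
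\begin{itemize}
\item $\R\oplus(\so(k-2)\ltimes\R^{k-2})$ if $\mathfrak l=\so(1,k)$;
\item $\uu(k-1)\ltimes\heis(2k-1)$ or $\R\oplus(\uu(k-2)\ltimes\heis(2k-3))$ if $\mathfrak l=\su(1,k)$, where $E$ has type $[2,2]$ or $[3,3]$ respectively;
\item given by the table of \S\ref{ss:nilp} if $\mathfrak l=\so(2,k)$.
\end{itemize}
This proves the first two assertions. For the last one, a boost gives $\so(1,k)$, and a space-like reflection gives $\so(2,k)$. Multiplication by $i$ on $\C^{1,k}$ gives $\su(1,k)$, and its product with a unipotent element gives $\uu(k-1)\ltimes\heis(2k-1)$. Unipotent elements give the remaining algebras.
\end{proof}

\subsection{Every conformal algebra is listed}

By Theorem \ref{thm:ASZ}, we may assume the hypotheses of Theorem \ref{thm:rigid}(2). Then $\g=\z(\Gamma)$, and Proposition \ref{prop:dichotomy} applies.

Suppose first that $M$ is not complete. By Proposition \ref{prop:hopf} and Lemma \ref{lem:central}, $\g$ is the fixed algebra of an automorphism of order at most $2$ of $\s\oplus\cc$, with $\s$ equal to $0$, $\so(1,k)$ or $\so(k)\ltimes\R^k$. Such an automorphism acts through an isometry of $\Hy^k$ or $\R^k$ having a fixed point. So the fixed algebra has the same form.

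Suppose now that $M$ is complete. Every element of finite order of $\pi_1(M)$ is conjugate into the maximal compact subgroup of $\Conf(\tEin)$. So it reads $(t,z)\mapsto(\pm t,Rz)$, where $R\in O(n)$ has no fixed vector, since the action is free. If the sign $+$ occurs for a non-trivial element, then $\g\subset\so(2)\oplus\so(n)$ is of compact type.

Otherwise, the subgroup preserving the time orientation is torsion-free and virtually cyclic, hence cyclic. If it is all of $\pi_1(M)$, Lemma \ref{lem:central} applies. If not, $\pi_1(M)$ exchanges the two ends of $\tEin$, and it is infinite dihedral. Its two generating involutions are conjugate to $(t,z)\mapsto(-t,-z)$, whose centralizer is the stabilizer $\so(1,n)$ of a time-like vector. So $\g$ is the stabilizer in $\so(1,n)$ of a vector of $\R^{1,n}$. It is one of $\so(1,n)$, $\so(1,n-1)$, $\so(n-1)\ltimes\R^{n-1}$ and $\so(n)$, which are all listed.

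\subsection{Realization}

Let $\gamma\in O(2,n)$ preserve the time orientation. A lift of $\gamma$ to $\tEin$ commutes with the translation by $2\pi$, so it moves $t$ by a bounded amount. After composition with a large power of this translation, it increases $t$ by at least $1$. It then acts freely, properly and cocompactly. The quotient is a closed Lorentzian manifold with conformal algebra $\z(\gamma)$. By Lemma \ref{lem:central}, this realizes items (2)--(4).

For $\s$ in item (1), Theorem \ref{thm:ASZ} gives a closed $M_1$, of dimension at least $3$, with isometry algebra $\s\oplus\cc$. Let $M=M_1\times S$, where $S$ is a closed surface of constant curvature $-c$. As $c\to\infty$, the eigenvalues of the Weyl operator of $M$ on bivectors, divided by $-c/(n-1)$, tend to
\[
n-3,\qquad -\frac{n-3}{n-2},\qquad\frac{2}{n-2}.
\]
The first is simple, with eigenline $\Lambda^2TS$, and it has the largest modulus because $n\geq5$. So for large $c$, every conformal transformation preserves the product structure. Its conformal factor is then constant, and equal to $1$ since the volume is finite. As $S$ has no Killing field, the conformal algebra of $M$ is $\s\oplus\cc$. \qed

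\end{document}
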